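\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\zb}{{\bar z}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Res}{Res}
\numberwithin{equation}{section}

\title{\sc Universal bounds, compactness and finiteness for entire solutions of the Ginzburg--Landau system}
\author{Claude}
\date{Autonomous unpublished manuscript}

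\begin{document}
\maketitle

\begin{abstract}
For every integer $q$, the solutions of $-\Delta u=u(1-|u|^2)$ in the plane with finite potential energy and degree $q$ form a compact set modulo translations. No symmetry, stability or nondegeneracy is assumed. It follows that these solutions obey a universal decay estimate, that they form finitely many connected families, and that their renormalized energy takes finitely many values. In particular, no equilibrium of two or more point vortices is a limit of entire solutions. This rules out the symmetry breaking by far apart vortices proposed by Ovchinnikov and Sigal. By the symmetry of components, the results apply to two linearly coupled Bose--Einstein condensates.
\end{abstract}

\section{Introduction}

We study the complex-valued entire solutions of the following model for two linearly coupled condensates or optical modes:
\begin{equation}\label{sys}
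\begin{cases}
-\Delta u+\alpha u=-\lambda|u|^2u+\beta v&\text{in }\R^2,\\
-\Delta v+\alpha v=-\lambda|v|^2v+\beta u&\text{in }\R^2,
\end{cases}
\end{equation}
where $\alpha,\beta\ge0$ and $\lambda>0$ are constants.

Our starting point is the work of Farina \cite{Far} on a family of real systems which contains \eqref{sys}. He shows that $u=v$, and then classifies non-negative solutions of several models by scalar theory. For wave functions with vortices the first step still works. The equation that remains, however, is the Ginzburg--Landau system
\begin{equation}\label{GL}
-\Delta u=u(1-|u|^2),\qquad u:\R^2\to\C,
\end{equation}
whose classification is a problem raised by Brezis, Merle and Rivi\`ere \cite{BMR}; see also \cite{BrOpen}. Solutions of degree $\pm1$ are radial \cite{Mir}, but a nonradial solution of higher degree has recently been found \cite{CLWY}. One is therefore led to ask how large the set of solutions of a given degree is, and first of all whether their vortices can be arbitrarily far apart. Ovchinnikov and Sigal \cite{OS} proposed to construct nonradial solutions out of far apart vortices.

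We prove that this set is compact modulo translations, in every degree. We deduce that it is locally a finite-dimensional analytic set, with finitely many connected components.

The proof rests on the following mechanism. Suppose that a sequence of solutions splits into pieces whose smallest mutual distance is of order $R\to\infty$. Each piece is polarized by the others and acquires a quadrupole moment of order $R^{-2}\log R$. This produces a term of definite sign, and of exact order $R^{-4}\log R$, in the balance of forces. The pieces are unknown solutions, possibly nonradial and degenerate, so the balance also contains much larger terms of unknown sign. We show that all these larger terms come from one function with a subanalytic differential, and that such a function cannot compensate a logarithm.

The results are stated in Section 2 and compared there with earlier work. Sections 3 to 6 analyse a splitting sequence, and Section 7 completes the proofs.

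\section{The model problem and the main results}

The reduction of \eqref{sys} to \eqref{GL} is Farina's argument, applied to complex functions.

\begin{proposition}[Symmetry of components]\label{sym}
Let $u,v\in L^3_{loc}(\R^2;\C)$ solve \eqref{sys} in the sense of distributions. Then $u=v$. If $\beta\le\alpha$, then $u=0$. If $\beta>\alpha$, then $u(z)=\kappa\, U(\sqrt{\beta-\alpha}\,z)$, where $\kappa=\sqrt{(\beta-\alpha)^+/\lambda}$ and $U$ is a smooth solution of \eqref{GL}.
\end{proposition}

\begin{proof}
By \cite[Lemma 2]{Br84}, a non-negative $g\in L^3_{loc}(\R^2)$ with $\Delta g\ge cg^3$, $c>0$, vanishes. Kato's inequality shows that this applies to $g=|u-v|$, with $c=\lambda/4$, and then to $g=(|u|-\kappa)^+$, with $c=\lambda$. So $u=v$ and $|u|\le\kappa$. Regularity and scaling give the rest.
\end{proof}

We recall the quantization theorem of \cite{BMR}. If a smooth solution of \eqref{GL} has finite potential energy $\int(1-|u|^2)^2$, then $|u|\to1$ at infinity and
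\begin{equation}\label{quant}
\int_{\R^2}(1-|u|^2)^2=2\pi q^2,
\end{equation}
where $q$ is the degree of $u$ at infinity. Let $\cS_q$ be the set of these solutions of degree $q$, with the topology of locally uniform convergence. The set $\cS_0$ consists of constants. If $q\neq0$, every element of $\cS_q$ has a zero. Our main result is the following.

\begin{theorem}[Universal bound and compactness]\label{main}
For every integer $q\ne0$ there is a constant $C_q$ such that, if $u\in\cS_q$ and $u(z_0)=0$, then
\begin{equation}\label{univ}
1-|u(z)|^2+|\nabla u(z)|^2\le\frac{C_q}{(1+|z-z_0|)^2}\qquad\text{for all }z\in\R^2.
\end{equation}
Moreover, the set $\{u\in\cS_q:\ u(0)=0\}$ is compact for uniform convergence on $\R^2$.
\end{theorem}

The zeros of $u\in\cS_q$ thus lie within distance $C_q^{1/2}$ of each other. By scaling we obtain:

\begin{corollary}[of Liouville type]\label{liou}
Let $q\neq0$ and $0<\varepsilon\le C_q^{-1/2}\delta$. The equation $-\varepsilon^2\Delta u=u(1-|u|^2)$ has no entire solution of degree $q$ and finite potential energy with two zeros at distance at least $\delta$.
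\end{corollary}

The renormalized energy of $u\in\cS_q$ is
\begin{equation}\label{W}
W(u)=\lim_{r\to\infty}\Big(\int_{B_r}\Big[\tfrac12|\nabla u|^2+\tfrac14(1-|u|^2)^2\Big]-\pi q^2\log r\Big).
\end{equation}

\begin{theorem}[Finiteness]\label{finite}
For every $q$, the space $\cS_q$ is locally homeomorphic to a real analytic subset of a finite-dimensional space. It has finitely many connected components, and $W$ is constant on each of them.
\end{theorem}

\begin{remark}
1) By the recent results \cite{CWYY,LYYYZ}, the condition $|u|\to1$ implies that the potential energy is finite. Hence the theorems cover all solutions with $|u|\to1$.

2) Shafrir \cite{Sha} proved that each $u\in\cS_q$ satisfies $1-|u|^2\sim q^2|z|^{-2}$. So the exponent in \eqref{univ} is sharp, and the constant must depend on $q$. For $|q|=1$ the theorems follow from Mironescu's classification \cite{Mir}. To our knowledge, no decay estimate uniform over $\cS_q$ was known for any $|q|\ge2$.

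3) The constant $C_q$ is not effective. We do not decide whether $\cS_q$ is finite modulo the symmetries of the equation.
\end{remark}

\begin{remark}
1) The leading order interaction of vortices does not prevent splitting. For every $q\ge2$, a regular polygon of $2q-1$ vortices of degree $1$, with a vortex of degree $1-q$ at its centre, is an equilibrium of point vortices of total degree $q$. Ovchinnikov and Sigal \cite{OS} sought solutions near large copies of such equilibria, using a correction of order $R^{-2}$ to the energy. Esposito \cite{Esp} showed that this correction vanishes for their configurations, and Kurzke \cite{Kur} that it vanishes for all equilibria. This left the existence of such solutions undecided. Corollary \ref{liou} excludes them, at large separation, for every configuration. It does not exclude polygonal solutions of bounded size.

2) Solutions of Ovchinnikov--Sigal type do exist for the closely related complex sine-Gordon II equation \cite{CGLYY}. The precise form of \eqref{GL} enters our proof through the coefficient $9p^4$ in Lemma \ref{moments}.

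3) Spectral information is available for radial vortices of small degree; see \cite{dPLMWY}. In view of the nonradial solution of degree $8$ or $9$ in \cite{CLWY}, we cannot assume that the pieces of a splitting sequence are radial. We use no information on their spectrum.
\end{remark}

\section{Estimates away from the vortices}

We identify $\R^2$ with $\C$ and write $z=re^{i\theta}$ and $a\cdot b=\re(a\bar b)$. For a solution $u$ put
\[
\sigma=1-|u|^2,\qquad h=\tfrac12\sigma^2,\qquad \omega=4\,\partial_zu\,\partial_z\bar u .
\]
Here $\omega$ is the Hopf differential, as in \cite{BBH}. The equation gives $\omega_\zb=h_z$.

Let $u\in\cS_q$. By the maximum principle $|u|\le1$, so each derivative of $u$ is bounded by an absolute constant. Also $\nabla u\to0$ at infinity, because limits of translates have modulus one and are therefore constant. Put $G=(\pi z)^{-1}*h$. Then $G_z$ is the Beurling transform of $h$ and lies in $L^2$. The entire function $\omega-G_z$ vanishes by the mean value property. Using the weak $(1,1)$ estimate and \eqref{quant}, we get
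\begin{equation}\label{G}
dG=\omega\,dz+h\,d\zb,\qquad |\{|\omega|>s\}|\le Cq^2/s\quad(s>0).
\end{equation}

Now take a sequence $u_n\in\cS_q$, $q\ne0$. We pass to subsequences freely and usually drop the index $n$. All constants are independent of $n$. If $\sigma_n(z_n)\not\to0$, the translates $u_n(z_n+\cdot)$ converge to a nonconstant solution, whose potential energy is at least $2\pi$ by \eqref{quant}. Starting from a zero of $u_n$ and repeating this at most $q^2$ times, we obtain sequences $b_1,\dots,b_J$ such that
\begin{equation}\label{bubbles}
|b_j-b_k|\to\infty\ \ (j\ne k),\qquad u_n(b_j+\cdot)\to U^j\in\cS_{q_j}\ \text{ in }C^\infty_{loc},\qquad q_j\ne0,
\end{equation}
and such that $\sigma_n(z_n)\to0$ whenever $\varrho(z_n)\to\infty$, where
\[
\varrho(z)=1+\min_j|z-b_j| .
\]
Our task is to prove that $J=1$.

We write $g=\cO(B)$ if $|\nabla^kg|\le C_kB\varrho^{-k}$ for all $k\ge0$. The symbol $O$ has its usual meaning. When we work around a single centre, $\varrho$ stands for $1+r$.

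\begin{lemma}\label{decay}
We have $u=\cO(1)$, $\sigma=\cO(\varrho^{-2})$ and $G=\cO(\varrho^{-1})$.
\end{lemma}

\begin{proof}
We use an interior estimate in the manner of \cite{BBH93}.

\smallskip
(R) \emph{Let $-\Delta v=\Sigma v$ in $B_2$, where $\Sigma=\varepsilon^{-2}(1-|v|^2)$, $|\Sigma|\le K$, $\varepsilon\le1$ and $\varepsilon^2K\le1/2$. Then $v$ and $\Sigma$ are bounded in $C^k(B_1)$ in terms of $k$ and $K$ only.}

\smallskip
Indeed, $v$ is locally bounded in $C^{1,1/2}$, and
\[
-\varepsilon^2\Delta\Sigma+2|v|^2\Sigma=2|\nabla v|^2,\qquad 2|v|^2\ge1 .
\]
Apply the maximum principle to derivatives and difference quotients of $\Sigma$. Their boundary values are at most a power of $1/\varepsilon$, and they enter with a factor $e^{-c/\varepsilon}$. Hence a $C^{k+1,1/2}$ bound on $v$ gives a $C^{k,1/2}$ bound on $\Sigma$ in a smaller disc. Schauder estimates then give a $C^{k+2,1/2}$ bound on $v$. This proves (R).

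Suppose that $\sigma(z_n)\varrho(z_n)^2\to\infty$. We use a doubling argument, as in \cite{PQS}. Let $y_n$ maximize $\sigma(y)^{1/2}(\varrho(z_n)/2-|y-z_n|)$. Then $\varepsilon_n=\sigma(y_n)^{1/2}\to0$, and $\sigma\le4\varepsilon_n^2$ on $B(y_n,T_n/\varepsilon_n)$ for some $T_n\to\infty$. By (R), $u(y_n+\cdot/\varepsilon_n)$ converges smoothly on compact sets to $e^{ig}$, where $g$ is harmonic in $\R^2$, $|\nabla g|\le2$ and $|\nabla g(0)|=1$. So $g$ is affine. Consequently $\varepsilon_n^2|\{|\omega|>\varepsilon_n^2/2\}|\to\infty$, which contradicts \eqref{G}.

Thus $\sigma\le C\varrho^{-2}$, and (R) gives the bounds on the derivatives. Finally $h\le C\sum_j(1+|z-b_j|)^{-4}$ gives $|G|\le C/\varrho$, and \eqref{G} controls the derivatives of $G$.
\end{proof}

A solution on an open set, together with a primitive $G$ of $\omega\,dz+h\,d\zb$, is called \emph{tame} if $|u|\ge1/2$ and the bounds of Lemma \ref{decay} hold. For a tame solution write
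\[
u=e^{\ell+i\varphi},\qquad f=2i\varphi_z=\cO(\varrho^{-1}),\qquad \ell=\cO(\varrho^{-2}).
\]
Then
\begin{equation}\label{polar}
f_\zb=\ell_z\bar f-\ell_\zb f,\qquad
\sigma=|f|^2-\Delta\ell-|\nabla\ell|^2,\qquad
\omega=(1-\sigma)(4\ell_z^2-f^2).
\end{equation}
The current $|u|^2\nabla\varphi$ is divergence free. So there is locally a real function $A$ with $A_z=|u|^2f/2$, and $A$ is single-valued if $u$ is an entire solution. Define
\[
\Phi=A+i\varphi-\tfrac12\bar Gf,\qquad F=\Phi_z,\qquad Y=\Phi_\zb,\qquad
\Gamma=G-\tfrac12\bar G\omega .
\]
The terms containing $\bar G$ remove the first nonlinear correction to the Cauchy--Riemann equations. They are a first order form of the K\'arm\'an--Tsien change of variables in gas dynamics \cite{Bers}.

Give weight $1$ to $f,\bar f,G,\bar G$ and weight $2$ to $\ell$, and add $1$ for each derivative. We denote by $[k]$ any universal finite sum of monomials of weight at least $k$, with coefficients that are entire functions of $\ell$. For a tame solution $[k]=\cO(\varrho^{-k})$.

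\begin{lemma}\label{ident}
For a tame solution, $F=f+[3]$, $\Gamma_z=-F^2+[6]$, $\Gamma_\zb=[6]$, and
\begin{equation}\label{Y}
Y=-\tfrac12f^2\,\overline{f^3}-f_z\,\overline{ff_z}+\tfrac14f_z\,\overline{Gf^2}-\tfrac14f^2\,\overline{Gf_z}+[7].
\end{equation}
In particular $Y=[5]$.
\end{lemma}

\begin{proof}
From \eqref{polar} and $\sigma=-2\ell+[4]$ we get $\ell=-\frac12|f|^2+[4]$ and $f_\zb=[4]$. Substituting again,
\[
f_\zb=-\tfrac12f_z\bar f^2+\tfrac12\overline{f_z}f^2+[6],\qquad
\sigma=|f|^2+2|f_z|^2+[6],\qquad
\omega=-f^2+|f|^2f^2+[6].
\]
By definition $Y=-\frac12(\sigma\bar f+\bar\omega f+\bar Gf_\zb)$, which gives \eqref{Y}. Next,
\begin{align*}
F&=(1-\tfrac12\sigma-\tfrac12h)f-\tfrac12\bar Gf_z=f-\tfrac12|f|^2f-\tfrac12\bar Gf_z+[5],\\
\Gamma_z&=\omega-\tfrac12h\omega-\tfrac12\bar G\omega_z=-f^2+|f|^2f^2+\bar Gff_z+[6]=-F^2+[6],
\end{align*}
and $\Gamma_\zb=h-\frac12|\omega|^2-\frac12\bar Gh_z=[6]$.
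\end{proof}

For a solution that is tame in an annulus we define the moments
\[
Q_m(r)=\frac1{2\pi i}\oint_{|z|=r}z^m\,d\Phi\qquad(m\ge0).
\]
The real part of $Q_0$ is the degree. Its imaginary part vanishes exactly when the current has zero flux. By Stokes' formula,
\begin{equation}\label{stokes}
Q_m(r_2)-Q_m(r_1)=-\frac m\pi\int_{r_1<r<r_2}z^{m-1}Y .
\end{equation}

We shall also use the following consequence of Cauchy's formula. If $g\to0$ at infinity and $\nu>1$ is not an integer, then
\begin{equation}\label{cauchy}
g_\zb=\cO(r^{-\nu-1})\quad\Longrightarrow\quad g=\sum_{0\le m<\nu-1}c_mz^{-m-1}+\cO(r^{-\nu}).
\end{equation}
For a solution that is tame near infinity, \eqref{stokes} and \eqref{cauchy} give
\begin{equation}\label{expan}
Q_m(r)=Q_m(\infty)+O(r^{m-4})\ \ (m\le3),\qquad F=\sum_{m=0}^3\frac{Q_m(\infty)}{z^{m+1}}+\cO(r^{-9/2}).
\end{equation}
In particular $f=q/z+\cO(r^{-2})$ for $u\in\cS_q$, so the limit \eqref{W} exists.

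Finally, let $u_0$ and $u_1=u_0e^{\eta+i\psi}$ be tame solutions. Subtracting their equations gives
\begin{equation}\label{lin}
\begin{cases}
\Delta\eta-\kappa\eta+\nabla(\ell_0+\ell_1)\cdot\nabla\eta-\nabla(\varphi_0+\varphi_1)\cdot\nabla\psi=0,\\
\Delta\psi+\nabla(\ell_0+\ell_1)\cdot\nabla\psi+\nabla(\varphi_0+\varphi_1)\cdot\nabla\eta=0,
\end{cases}
\end{equation}
where now $\kappa=(e^{2\ell_1}-e^{2\ell_0})/(\ell_1-\ell_0)=2+\cO(r^{-2})$. With $u_1=u_0$ in the coefficients, this is the linearized equation for $u_0(\eta+i\psi)$.

\begin{lemma}\label{inter}
If $(\eta,\psi)$ solves \eqref{lin} and $|\eta|+|\psi|\le K$ for $\rho/2\le r\le2\rho$, then on $r=\rho$
\[
\psi=\cO(K),\qquad \eta=\cO(K\rho^{-2}),\qquad \Delta\psi=\cO(K\rho^{-4}).
\]
\end{lemma}

\begin{proof}
After scaling to $\rho=1$, the system expresses $\Delta\eta-2\rho^2\eta$ and $\Delta\psi$ by terms of order at most one with uniformly smooth coefficients. The term $2\rho^2\eta$ has a constant coefficient of the good sign, so the interior $H^k$ estimates are uniform in $\rho$. The first equation then bounds $\rho^2\eta$ and its derivatives, and the second gives the bound on $\Delta\psi$.
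\end{proof}

\section{An analytic family of profiles}\label{secfam}

Fix $U\in\cS_p$ with $p\ne0$. By Lemma \ref{decay}, applied to a constant sequence, $U$ is tame near infinity. Put
\[
\cN(u)=\Delta u+(1-|u|^2)u,\qquad \cL_U\phi=\Delta\phi+(1-|U|^2)\phi-2(U\cdot\phi)U .
\]
We deal with the possible degeneracy of $U$ by an analytic Lyapunov--Schmidt reduction, as in \cite{Sim}.

Let $C^k_\nu$ be the space of real functions $g$ on $\R^2$ such that $\varrho(z)^{-\nu}g(z+\frac12\varrho(z)\,\cdot)$ is bounded in $C^{k,1/2}(B_1)$, uniformly in $z$. Let $D=\{\eta:\ \eta,\nabla\eta,\Delta\eta\in C^{10}_{-2}\}$. The operator $\Delta-2$ is an isomorphism from $D$ onto $C^{10}_{-2}$, because its fundamental solution and the gradient of the latter are integrable and decay exponentially. By the Newton potential and Schauder estimates, $\Delta$ is an isomorphism from $C^{12}_{-1/2}$ onto the functions of integral zero in $C^{10}_{-5/2}$.

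Let $\mathcal X$ be the Banach space of complex functions, locally of class $C^{12,1/2}$, that have near infinity the form $U(\eta+i\psi)$ with $(\eta,\psi)\in D\times C^{12}_{-1/2}$. Define $\mathcal Y$ in the same way, with $C^{10,1/2}$ and $C^{10}_{-2}\times C^{10}_{-5/2}$.

\begin{lemma}
The operator $\cL_U:\mathcal X\to\mathcal Y$ is Fredholm. Its range has a complement $\cZ$ consisting of compactly supported functions.
\end{lemma}

\begin{proof}
Near infinity $\cL_U$ acts on $(\eta,\psi)$ by the left side of \eqref{lin}. This is $(\Delta-2,\Delta)$ plus terms that decay faster than $\mathcal Y$ requires, by a factor $r^{-1/2}$ at least. When cut off to $r\ge L$, these terms have norm $O(L^{-1/2})$. So $\cL_U$ agrees near infinity with an operator on the plane that is injective and whose range is complemented by a bump function.

Using cut-off functions, patch its inverse with the inverse of the Dirichlet Laplacian on a larger disc. This gives $T:\mathcal Y\to\mathcal X$. The errors come from the bump function and from compactly supported operators of order at most one. Hence $T\cL_U-I$ and $\cL_UT-I$ are compact, and the values of the latter are supported in a fixed disc. Both claims follow.
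\end{proof}

Take a cut-off function $\chi$ equal to $1$ near infinity and to $0$ on a disc that contains the zeros of $U$ and the supports of the elements of $\cZ$. Set
\[
u[\phi]=e^{\chi\phi/U}\big(U+(1-\chi)\phi\big).
\]
The map $\phi\mapsto e^{-\chi\phi/U}\cN(u[\phi])$ is given near infinity by the left side of \eqref{lin}, with $u_0=U$ and $u_1=u[\phi]$. It is therefore analytic from $\mathcal X$ to $\mathcal Y$, and its derivative at $0$ is $\cL_U$. The analytic implicit function theorem gives an analytic family $U_t=u[\phi_t]$, with $t$ near the origin of a finite-dimensional space, such that
\begin{equation}\label{fam}
\begin{gathered}
U_0=U,\qquad Z_t:=\cN(U_t)\in\cZ,\\
\text{the }\partial_{t_k}U_t|_{t=0}\text{ form a basis of }\{\phi\in\mathcal X:\ \cL_U\phi\in\cZ\}.
\end{gathered}
\end{equation}

From now on $L$ is a large fixed radius. In $r\ge L$ the function $U_t$ solves \eqref{GL}. The closed form $\omega\,dz+h\,d\zb$ is $O(r^{-2})$ there, so it has a primitive $G_t$ that vanishes at infinity. By (R), $U_t$ is tame in $r\ge L$, uniformly in $t$. Its moment $Q_0$ equals $p$, because $f_t-f_0=O(r^{-3/2})$.

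The functions $f_t$, $\ell_t$, $G_t$ are analytic in $t$ in the weighted norms. By \eqref{Y}, $t\mapsto r^5Y_t$ is analytic with values in the bounded functions. By \eqref{stokes}, the moments $Q_m(\infty)$, $m\le3$, are analytic in $t$. We centre the family by setting
\[
c(t)=Q_1(\infty)/p,\qquad V_t=U_t(\cdot+c(t)).
\]
After a translation of $U$ we may assume that $c(0)=0$. By \eqref{expan}, the limiting moments of $V_t$ are $p,\ 0,\ M_2(t),\ M_3(t)$, where $M_2$ and $M_3$ are analytic. For $V_t$ we have
\begin{equation}\label{prof}
f=p/z+\cO(r^{-3}),\qquad G=p^2/z+\cO(r^{-3}).
\end{equation}
Let $w(t)=W(V_t)$, defined by \eqref{W} with degree $p$. A dot denotes the derivative in $t$ along a unit vector.

\begin{lemma}\label{var}
For the family $V_t$,
\begin{equation}\label{dots}
\dot\varphi=-\im\Big(\frac{\dot M_2}{2z^2}+\frac{\dot M_3}{3z^3}\Big)+\cO(r^{-4}),\qquad \dot\ell=\cO(r^{-4}).
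\end{equation}
The function $w$ is analytic, and $\dot w=-\int\cN(V_t)\cdot\dot V_t$.
\end{lemma}

\begin{proof}
Suppose that $|\dot\varphi|+|\dot\ell|=O(r^\nu)$ with $\nu<0$. Lemma \ref{inter} and integration from infinity give $\dot f,\dot G=\cO(r^{\nu-1})$ and $\dot\ell=\cO(r^{\nu-2})$. Hence the derivative of any $[k]$ is $\cO(r^{\nu-k})$.

This applies with $\nu=-1/2$. So $\dot F_\zb=\dot Y_z=\cO(r^{-13/2})$, and \eqref{cauchy} gives
\[
\dot F=\dot M_2z^{-3}+\dot M_3z^{-4}+\cO(r^{-5}).
\]
As $\dot F-\dot f=\cO(r^{-7/2})$, we get $\dot f=\cO(r^{-3})$. We may therefore take $\nu=-2$. Then $\dot F-\dot f=\cO(r^{-5})$, and \eqref{dots} follows.

Now differentiate the energy on $B_r$. The boundary term $\oint\partial_rV_t\cdot\dot V_t$ tends to zero uniformly in $t$, which proves the formula for $\dot w$. Its right side equals $-\int Z_t\cdot(\dot U_t+\dot c\cdot\nabla U_t)$ and is analytic.
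\end{proof}

\section{The polarization of a vortex}\label{secpol}

In this section $u=u_n$ are entire solutions that converge locally to $U$. They are assumed to be uniformly tame in $L\le r\le40R$, where $R=R_n\to\infty$.

Fix a disc $B$ on which $iU$ and the $\partial_{t_k}U_t|_{t=0}$ are linearly independent. Let $(\gamma,t)=(\gamma_n,t_n)\to0$ minimize $\|u-e^{i\gamma}U_t\|_{L^2(B)}$ near the origin. This choice does not depend on $R$. We replace $u$ by $e^{-i\gamma}u$, which does not affect $f$, $\ell$, $G$ or $d\Phi$. Then $\phi=u-U_t$ is orthogonal in $L^2(B)$ to $iU_t$ and to the $\partial_{t_k}U_t$. For $r\ge L$ write $u=U_te^{\eta+i\psi}$, with $\psi\to0$ locally.

\begin{lemma}\label{comp}
We have $|Z_t|=O(R^{-2})$, and $\phi=O(R^{-2})$ in $C^2$ of every fixed disc. For $4L\le r\le10R$,
\[
\psi=\cO(r^2R^{-2}),\qquad\eta=\cO(R^{-2}),\qquad 2i\psi_z=H(z)+\cO(R^{-2}r^{-1/2}),
\]
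where $H$ is holomorphic in $B_{10R}$, $|H|\le C/R$ and $|H(0)|\le C/R^2$.
\end{lemma}

\begin{proof}
The currents of $u$ and $U_t$ have zero flux, so the mean of $\psi_r$ on a circle is $O(r^{-3})$. Since $|\nabla\psi|\le C/r$, the function $\psi$ is bounded. Hence
\[
\mu:=R^{-2}+|Z_t|+\sup_{B_L}|\phi|+\sup_{L\le r\le40R}r^{-2}(|\eta|+|\psi|)\longrightarrow0 .
\]
For $2L\le r\le20R$, Lemma \ref{inter} gives $\psi=\cO(\mu r^2)$, $\eta=\cO(\mu)$ and $\Delta\psi=\cO(\mu r^{-2})$. Let $\chi=0$ for $r\le2L$ and $\chi=1$ for $r\ge3L$, and put
\[
P(z)=\chi\psi(z)-\frac1{2\pi}\int_{B_{20R}}\log\frac{|z-y|}{|y|}\,\Delta(\chi\psi)(y)\,dy,\qquad H=2iP_z .
\]
The integral is $O(\mu\log^2(2+r))$. So $P$ is harmonic in $B_{20R}$, $P(0)=0$, and
\begin{equation}\label{P}
|P|\le C(1+\mu R^{1/2}),\qquad \psi=P+\cO(\mu r^{1/2})\quad(4L\le r\le10R).
\end{equation}
On $r=R$ we have $f=p/z+H+O(R^{-2}+\mu R^{-1/2})$ and $|f|\le C/R$. Also $\oint f^2dz=O(R^{-3})$, because $\oint dG=0$. As $\oint(p/z+H)^2dz=4\pi ipH(0)$, we obtain
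\begin{equation}\label{H0}
|H(0)|\le C(R^{-2}+\mu R^{-1/2}+\mu^2).
\end{equation}
The lemma follows from these estimates once we know that $\mu=O(R^{-2})$.

Suppose that $\mu R^2\to\infty$. By \eqref{P}, \eqref{H0} and Taylor's formula for $P$,
\begin{equation}\label{small}
(|\eta|+|\psi|)/\mu\le o(1)\,r^2+Cr^{1/2}\qquad(L\le r\le40R).
\end{equation}
For $r\ge10R$ we have simply used that $\eta$ and $\psi$ are bounded. By elliptic estimates $\phi/\mu$ converges locally to some $\phi_\infty$, and $\cL_U\phi_\infty=-\lim Z_t/\mu\in\cZ$. By \eqref{small} and the definition of $\mu$, we have $\phi_\infty\ne0$.

Write $\phi_\infty=U(\eta_\infty+i\psi_\infty)$ near infinity. Then $|\eta_\infty|+|\psi_\infty|\le Cr^{1/2}$. Lemma \ref{inter} gives $\eta_\infty=\cO(r^{-3/2})$ and $\Delta\psi_\infty=\cO(r^{-7/2})$. Hence $\psi_\infty=c_0+c_1\log r+\cO(r^{-1})$. The vanishing of the two fluxes passes to the limit as
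\[
\oint|U|^2(\partial_r\psi_\infty+2\eta_\infty\partial_r\varphi)=0,
\]
so $c_1=0$. Applying Lemma \ref{inter} once more, we find that $\phi_\infty-c_0iU\in\mathcal X$. By \eqref{fam}, $\phi_\infty$ lies in the span of $iU$ and the $\partial_{t_k}U_t|_{t=0}$. It is also orthogonal to this span in $L^2(B)$. So $\phi_\infty=0$, a contradiction.
\end{proof}

We now move the origin to $c(t)$. The profile $U_t$ becomes $V_t$, and Lemma \ref{comp} remains valid for $5L\le r\le9R$. The next lemma is the source of the logarithm.

\begin{lemma}\label{moments}
Let $s=H'(0)=O(R^{-2})$. The moments of $u$ satisfy
\[
Q_2(R)=M_2(t)+9p^4\,\bar s\log R+O(R^{-2}),
\]
\[
Q_1(R)=O(R^{-1}),\qquad Q_3(R)=M_3(t)+O(R^{-1}),\qquad |Q_m(R)|\le CR^{m-4}\quad(m\ge4),
\]
with $C$ independent of $m$.
\end{lemma}

\begin{proof}
For $m\ge5$ use \eqref{stokes} and $Y=O(r^{-5})$. From now on $m\le4$ and $5L\le r\le R$.

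Choose the constant $g$ so that $G-g$ agrees at the point $5L$ with the primitive belonging to $V_t$. We first use $G-g$ as the primitive for $u$, and we call the resulting moments $Q'_m$. Let $\delta$ denote the difference between a quantity for $u$ and the same quantity for $V_t$. Put $\vartheta=r^{-1/2}+r/R$. Lemma \ref{comp} gives
\[
\delta f=sz+\cO(R^{-2}r\vartheta),\qquad \delta\ell=\cO(R^{-2}).
\]
By \eqref{prof}, $\delta\omega=-2ps+\cO(R^{-2}\vartheta)$ and $\delta h=\cO(R^{-2}r^{-2})$. Integrating,
\[
\delta G=-2psz+\cO(R^{-2}r\vartheta).
\]
At $r=R$ this shows that $g=O(1/R)$, so $u$ is still tame with the primitive $G-g$. It follows that $\delta[k]=O(R^{-2}r^{2-k})$.

We linearize \eqref{Y} at $(f,G)=(p/z,\,p^2/z)$ in the direction $(sz,\,-2psz)$. The variations of
\[
f^3,\quad ff_z,\quad Gf^2,\quad Gf_z\qquad\text{are}\qquad 3p^2s/z,\quad0,\quad0,\quad3p^2s/z .
\]
Those of $f^2$ and $f_z$ are $2ps$ and $s$. Hence
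\[
\delta Y=-\frac{9p^4}{4}\,\frac{\bar s}{z^2\zb}+\Big(p^2-\frac{p^4}4\Big)\frac{s}{\zb^3}+O(R^{-2}r^{-3}\vartheta).
\]
We insert this in \eqref{stokes}. The function $z\zb^{-3}$ has mean zero on circles, $\int_{5L}^R\vartheta\,dr/r\le C$, and $\delta Q_m(5L)=O(R^{-2})$. So at radius $R$,
\[
\delta Q_1=O(R^{-2}),\quad \delta Q_2=9p^4\bar s\log R+O(R^{-2}),\quad\delta Q_3=O(R^{-1}),\quad\delta Q_4=O(1).
\]
The first three moments of $V_t$ are given by \eqref{expan}. Its fourth moment is bounded: by \eqref{Y} and \eqref{prof}, its function $Y$ is a constant multiple of $z^{-2}\zb^{-3}$ up to $O(r^{-7})$. Thus the $Q'_m$ satisfy the lemma, and moreover $Q_1'(R)=O(R^{-2})$.

Returning to the primitive $G$ changes $\Phi$ by $-\frac12\bar gf$. Integrating by parts and using Lemma \ref{ident},
\[
Q_m(R)=Q'_m(R)+\frac{m\bar g}{4\pi i}\oint z^{m-1}f\,dz=Q'_m(R)+\frac{m\bar g}2\,Q'_{m-1}(R)+O(R^{m-4}).
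\]
Since $g=O(1/R)$, the lemma follows.
\end{proof}

\section{The balance of forces}\label{secbal}

We return to \eqref{bubbles} and assume that $J\ge2$. Put $100R=\min_{j\ne k}|b_j-b_k|$. The other distances may be much larger. We apply Sections \ref{secfam} and \ref{secpol} to each $U^j$, with this same $R$, and we move $b_j$ to the centre used in Lemma \ref{moments}. The corresponding objects are denoted by $t_j$, $Z_j$, $w_j$, $M_{jm}$, $Q_{jm}$ and $H_j$. Put
\[
M^*_{j2}=M_{j2}+9q_j^4\,\overline{H_j'(0)}\log R,\qquad M^*_{j3}=M_{j3}.
\]

\begin{lemma}\label{outer}
There are points $a_j=b_j+O(1/R)$ such that, outside the discs $B(b_j,2R)$,
\[
F=F_0+O(R^{-3}\varrho^{-2}),\qquad
F_0=\sum_j\Big(\frac{q_j}{z-a_j}+\frac{M^*_{j2}}{(z-a_j)^3}+\frac{M^*_{j3}}{(z-a_j)^4}\Big).
\]
\end{lemma}

\begin{proof}
Let $\chi$ vanish in the discs $B(b_j,R/4)$ and equal $1$ outside the discs $B(b_j,R/2)$. Put $\Xi=(\pi z)^{-1}*(\chi Y)$. Since $|\chi Y|\le C\sum_j(R+|z-b_j|)^{-5}$, we have $\Xi=O(R^{-3}\varrho^{-1})$. By interior estimates, $\nabla\Xi=O(R^{-3}\varrho^{-2})$ for $\varrho\ge R$.

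Where $\chi=1$ we have $d\Phi-d\Xi=(F-\Xi_z)\,dz$. So $F-\Xi_z$ is holomorphic there. It vanishes at infinity, hence it is the sum of its principal parts:
\[
F-\Xi_z=\sum_j\sum_{m\ge0}\frac{c_{jm}}{(z-b_j)^{m+1}},\qquad c_{j0}=q_j,\qquad |c_{jm}-Q_{jm}(R)|\le CR^{m-4}.
\]
For $|z-b_j|\ge2R$ we have $\sum_{m\ge1}R^{m-4}|z-b_j|^{-m-1}\le CR^{-3}|z-b_j|^{-2}$. Apply Lemma \ref{moments}, and absorb the term $m=1$ by taking $a_j=b_j+c_{j1}/q_j$. This shift costs $O(R^{-2}|z-b_j|^{-3}+R^{-1}|z-b_j|^{-4})$, which is within the stated error.
\end{proof}

Write $a_{jk}=a_j-a_k$ and
\[
S_j(z)=\sum_{k\ne j}\frac{q_k}{z+a_{jk}},\qquad s_j=S_j'(0)=-\sum_{k\ne j}\frac{q_k}{a_{jk}^2}.
\]
With the origin at $b_j$, Lemma \ref{outer} and \eqref{prof} give
\begin{equation}\label{match}
2i\psi_z=S_j(z)+O(R^{-3})\qquad\text{on }r=2R .
\end{equation}
Comparing with Lemma \ref{comp} and using Cauchy's estimate, we get $H_j'(0)=s_j+O(R^{-7/2})$.

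We now regard $a=(a_j)$ and $t=(t_j)$ as independent variables, and we define
\[
\cH(a,M)=-\pi\re\sum_{j\ne k}\mathcal D_j\mathcal D_k\log(a_j-a_k),\qquad
\mathcal D_j=q_j+\frac{M_{j2}}{2}\partial_{a_j}^2+\frac{M_{j3}}{6}\partial_{a_j}^3,
\]
\[
\cA(a,t)=\sum_jw_j(t_j)+\cH(a,M(t)).
\]
Let $\Lambda$ be the generator of dilations, that is, the vector $(\dot a,\dot t)=(a,0)$. Let $Z=(Z_j)$.

\begin{proposition}\label{balance}
At the points $(a,t)$ given by the sequence $u_n$, and for all vectors $\dot a$, $\dot t$,
\begin{align}
|d_a\cA(\dot a)|&\le CR^{-3}\log R\,\sum_{j\ne k}|\dot a_{jk}|\,|a_{jk}|^{-2},\label{Ea}\\
|d_t\cA(\dot t)|&\le CR^{-4}\log R\,|\dot t|+CR^{-2}|dZ(\dot t)|,\label{Et}\\
C^{-1}R^{-4}\log R&\le-d\cA(\Lambda)\le CR^{-4}\log R .\label{Ed}
\end{align}
\end{proposition}

\begin{proof}
\emph{Proof of \eqref{Ea}.} Choose a smooth partition of unity $(\chi_j)$ such that $|\nabla\chi_j|\le C/\varrho$ and $|z-a_j|\le2\min_k|z-a_k|$ on the support of $\chi_j$. Put $X=\sum_j\dot a_j\chi_j$. Then $X=\dot a_j$ on $B(b_j,3R)$. If $a_k$ is the centre nearest to $z$, then $\nabla X=\sum_j\dot a_{jk}\nabla\chi_j$, and only indices with $|a_{jk}|\le3|z-a_k|$ contribute. Hence
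\[
\int\varrho^{-3}|\nabla X|\le C\sum_{j\ne k}|\dot a_{jk}|\,|a_{jk}|^{-2}.
\]
The function $\Gamma$ is smooth in the plane and tends to zero at infinity, so $\int d\Gamma\wedge dX=0$. By Lemmas \ref{ident} and \ref{outer}, $d\Gamma=-F_0^2\,dz+O(R^{-3}\varrho^{-3})$ on the support of $dX$. Moreover,
\[
\re\int F_0^2X_\zb=-\pi\re\sum_j\dot a_j\Res_{a_j}F_0^2=d_a\cH(a,M^*)(\dot a),
\]
because $\Res_{a_j}F_0^2=2\sum_{k\neq j}\mathcal D_j\mathcal D_k\,a_{jk}^{-1}$ when the operators are formed with $M^*$. Therefore
\begin{equation}\label{force}
|d_a\cH(a,M^*)(\dot a)|\le CR^{-3}\sum_{j\ne k}|\dot a_{jk}|\,|a_{jk}|^{-2}.
\end{equation}
As a function of $a$, with $M$ and $M^*$ fixed,
\begin{equation}\label{diff}
\cH(a,M^*)-\cH(a,M)=-\pi\re\sum_j(M^*_{j2}-M_{j2})\,s_j(a)+\re\sum_{j\ne k}\sum_{m=4}^5e_{jkm}\,a_{jk}^{-m},
\end{equation}
where $M^*_{j2}-M_{j2}$ and the constants $e_{jkm}$ are $O(R^{-2}\log R)$. This proves \eqref{Ea}.

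\medskip
\emph{Proof of \eqref{Ed}.} Take $\dot a=a$ in \eqref{force} and \eqref{diff}. Since $s_j$ is homogeneous of degree $-2$,
\[
d\cA(\Lambda)=-18\pi\log R\,\sum_jq_j^4|s_j|^2+O(R^{-4}).
\]
It remains to exclude that $R^2s_j\to0$ for all $j$ along a subsequence.

We may assume that $a_1$ belongs to a closest pair, and that each $(a_j-a_1)/R$ either converges to a point $z_j$ or tends to infinity. Let $I$ be the set of indices of the first kind. It has at least two elements, and the $z_j$ are distinct. Put
\[
g(z)=\sum_{j\in I}\frac{q_j}{z-z_j},\qquad q_I=\sum_{j\in I}q_j .
\]
By \eqref{force}, $RS_j(0)\to0$. If also $R^2s_j\to0$, then $g(z)=q_j/(z-z_j)+O(|z-z_j|^2)$ near each pole. The residue theorem, applied to $zg^2$ and $z^2g^3$, then gives
\[
q_I^2=\sum_{j\in I}q_j^2,\qquad q_I^3=\sum_{j\in I}q_j^3 .
\]
The first identity implies $|q_j|<|q_I|$ for all $j\in I$, hence $\sum_I|q_j|^3<|q_I|^3$. This contradicts the second identity.

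\medskip
\emph{Proof of \eqref{Et}.} It suffices to vary one $t_j$ along a unit vector. Put the origin at $b_j$, normalize the phase of $u$ as in Section \ref{secpol}, and write $V=V_{t_j}$. Let $\chi=0$ for $r\le5L$ and $\chi=1$ for $r\ge6L$, and set
\[
\Psi=\chi\psi,\qquad v=e^{-i\Psi}u,\qquad \zeta=v-V,\qquad\Theta=\zeta+i\Psi V .
\]
For $r\ge6L$ we have $v=e^\eta V$. By Lemma \ref{comp}, in $B_{2R}$,
\[
|\zeta|+\varrho|\nabla\zeta|+\varrho^{-1}|\nabla\Psi|+|\Delta\Psi|\le CR^{-2}.
\]
The equation for $u$ reads $\cN(v)+2i\nabla\Psi\cdot\nabla v+i(\Delta\Psi)v=|\nabla\Psi|^2v$. As $\Psi\cN(V)=0$, we have $\cL_V(i\Psi V)=2i\nabla\Psi\cdot\nabla V+i(\Delta\Psi)V$. Therefore
\[
\cN(V)+\cL_V\Theta=|\nabla\Psi|^2v+O(R^{-4}).
\]
By \eqref{dots}, $|\dot V|\le C\varrho^{-2}$ and $|v\cdot\dot V|\le C\varrho^{-4}$. So the scalar product of the right side with $\dot V$ is $O(R^{-4}\varrho^{-2})$. Green's formula and Lemma \ref{var} give
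\[
\dot w_j=\int_{B_{2R}}\Theta\cdot\cL_V\dot V+\oint_{r=2R}\big(\Theta_r\cdot\dot V-\Theta\cdot\dot V_r\big)+O(R^{-4}\log R).
\]
The function $\cL_V\dot V$ is the derivative of $Z_t(\cdot+c(t))$ with respect to $t$. It is supported in a fixed disc and is $O(|\dot Z_j|+R^{-2})$. So the first integral is $O(R^{-2}|\dot Z_j|+R^{-4})$.

On the circle, $\Theta=V(e^\eta-1+i\psi)$ and $\dot V=V(\dot\ell+i\dot\varphi)$. By Lemmas \ref{var} and \ref{comp}, the second integrand is $\psi_r\dot\varphi-\psi\dot\varphi_r+O(R^{-5})$. By \eqref{match}, $\psi$ equals $\im\int_0^zS_j$ plus a bounded constant, with an error $O(R^{-2})$ whose gradient is $O(R^{-3})$. Using \eqref{dots} and the orthogonality of the Fourier modes, the boundary integral is
\[
2\pi\re\Big(\frac{\dot M_{j2}}2S_j'(0)+\frac{\dot M_{j3}}6S_j''(0)\Big)+O(R^{-4})=-d_M\cH(a,M)(\dot M)+O(R^{-4}).
\]
This proves \eqref{Et}.
\end{proof}

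\section{Proofs of the main results}

We call a set or a map \emph{definable} if it is definable in the structure $\R_{\rm an}$, that is, globally subanalytic. We use the following facts from \cite{vdD,vdDM}.
\begin{itemize}
\item Semialgebraic maps are definable, and so are restrictions to a ball of maps analytic near its closure. First order definitions preserve definability.
\item A definable subset of $\R$ is a finite union of points and intervals. Their number is bounded in a definable family.
\item A definable map has a definable section over its image, and it is $C^1$ on the cells of a finite cylindrical decomposition.
\item A definable function of one variable has convergent Puiseux expansions at $0^+$ and at $+\infty$.
\end{itemize}
The next lemma is modelled on the characteristic exponents of Kurdyka, Mostowski and Parusi\'nski \cite{KMP}.

\begin{lemma}\label{nolog}
On an open subset of a Euclidean space, let $\cA$ and $\epsilon>0$ be $C^1$ functions, let $x$ be a $C^1$ map, and let $\tau$ be a function. Assume that $d\cA$, $\epsilon$, $x$, $\tau$ are definable. Fix $K\ge1$. Let $E$ be the set of points at which $|x|\le K$ and
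\begin{equation}\label{key}
|d\cA-\tau\epsilon^3d\epsilon|\le K\tau\epsilon^4|dx|+K\epsilon^3|d\epsilon|\qquad\text{on every vector.}
\end{equation}
Then $E$ contains no sequence along which $\tau\to+\infty$ and $\epsilon\tau^k\to0$ for every $k$.
\end{lemma}

\begin{proof}
Suppose that there is such a sequence. The image $\Pi$ of $E$ under $(\epsilon,\tau)$ is definable. For each $\tau$ there is $e(\tau)>0$, depending definably on $\tau$, such that the segment $(0,e(\tau))\times\{\tau\}$ is either contained in $\Pi$ or disjoint from it. For some $k$ and all large $\tau$ we have $e(\tau)\ge\tau^{-k}$. So the first alternative holds at the late terms of our sequence. It then holds for all large $\tau$, since the set where it holds is definable and unbounded.

Take a definable section $\Pi\to E$. By cell decomposition it is $C^1$ on a set $\{\tau>\tau_1,\ 0<\epsilon<e_1(\tau)\}$, with $e_1$ continuous and positive. We regard $\cA$ and $x$ as functions on this set. Then \eqref{key} gives
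\[
|\partial_\epsilon\cA-\tau\epsilon^3|\le K\tau\epsilon^4|\partial_\epsilon x|+K\epsilon^3,\qquad
|\partial_\tau\cA|\le K\tau\epsilon^4|\partial_\tau x| .
\]
For fixed $\tau$, the Puiseux expansion of the bounded map $x$ shows that $\epsilon\,\partial_\epsilon x\to0$ as $\epsilon\to0$. So the limit $\cA(0,\tau)$ exists, and
\[
\big|\cA(\epsilon,\tau)-\cA(0,\tau)-\tfrac14\tau\epsilon^4\big|\le\big(\tfrac14K+o(1)\big)\epsilon^4 .
\]
The number of intervals of monotonicity of each component of $x(\epsilon,\cdot)$ is bounded independently of $\epsilon$. Hence the length of this curve is bounded by a constant $K'$. For fixed $\tau$ and small $\epsilon$,
\[
|\cA(\epsilon,2\tau)-\cA(\epsilon,\tau)|\le2K\tau\epsilon^4\int_\tau^{2\tau}|\partial_\tau x| .
\]
Letting $\epsilon\to0$ gives $\cA(0,2\tau)=\cA(0,\tau)$. Dividing by $\epsilon^4$ then gives
\[
\liminf_{\epsilon\to0}\int_\tau^{2\tau}|\partial_\tau x|\ \ge\ \frac{\tau/4-K/2}{2K\tau}\ \ge\ \frac1{16K}\qquad\text{for }\tau>\max(\tau_1,4K).
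\]
Adding this over more than $16KK'$ consecutive dyadic intervals contradicts the bound on the length.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $J=1$ in \eqref{bubbles}. Otherwise Section \ref{secbal} applies. Consider the set of all $(a,t)$ such that the $a_j$ are distinct and $t$ lies in a small ball. On this set define
\[
y=(a_{jk}^{-1})_{j\ne k},\qquad\epsilon=|y|,\qquad x=\big(t,\ y/\epsilon,\ Z(t)/\epsilon^2\big),\qquad\tau=-\epsilon^{-4}d\cA(\Lambda).
\]
The functions $w_j$, $M$ and $Z$ are analytic, and $d\cH$ is rational. So $d\cA$, $\epsilon$, $x$ and $\tau$ are definable.

Along our sequence, $\epsilon$ is comparable to $1/R$, and $x$ is bounded by Lemma \ref{comp}. By \eqref{Ed}, $\tau$ is comparable to $\log(1/\epsilon)$.

Given a vector $\xi$, put $\xi'=\xi+\epsilon^{-1}d\epsilon(\xi)\Lambda$. We have $d\epsilon(\Lambda)=-\epsilon$, while $t$ and $y/\epsilon$ are invariant under dilations. Hence $d\epsilon(\xi')=0$, $dt(\xi')=dt(\xi)$, and
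\[
d\cA(\xi')=d\cA(\xi)-\tau\epsilon^3d\epsilon(\xi),\qquad
|dy(\xi')|\le\epsilon|dx(\xi)|,\qquad
|dZ(\xi')|\le\epsilon^2|dx(\xi)|+C\epsilon|d\epsilon(\xi)| .
\]
The sum in \eqref{Ea} is at most $C|dy(\dot a)|$. Applying \eqref{Ea} and \eqref{Et} to $\xi'$, we obtain \eqref{key} with $K$ independent of $n$. This contradicts Lemma \ref{nolog}. So $J=1$.

Suppose that \eqref{univ} fails for every constant, along solutions $u_n$ with zeros $z_n$. Start the construction \eqref{bubbles} with $b_1=z_n$. Then $\varrho=1+|z-z_n|$, and Lemma \ref{decay} gives a contradiction. This proves \eqref{univ}.

Finally, let $u_n\in\cS_q$ with $u_n(0)=0$. A subsequence converges locally, and by \eqref{univ} the limit belongs to $\cS_q$. The $u_n$ are uniformly tame outside a fixed disc. By \eqref{expan}, $|\nabla(\varphi_n-q\theta)|\le Cr^{-2}$ there. Together with \eqref{univ}, this shows that the convergence is uniform on $\R^2$.
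\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
We may assume that $q\ne0$. Let $U\in\cS_q$, and let $U_t$ be the family \eqref{fam}. If $Z_t=0$, then $e^{i\gamma}U_t\in\cS_q$.

Conversely, let $u_n\to U$ in $\cS_q$. Since $U$ has nonzero degree, the $u_n$ have zeros in a fixed disc. By Theorem \ref{main} and (R), they are uniformly tame outside a larger disc. So Lemma \ref{comp} holds for \emph{every} sequence $R_n\to\infty$, with the same $(\gamma_n,t_n)$. This is possible only if, for large $n$, $Z_{t_n}=0$ and $u_n=e^{i\gamma_n}U_{t_n}$ on $B_1$. Solutions of \eqref{GL} are real analytic, so the equality holds in $\R^2$.

The map $(\gamma,t)\mapsto e^{i\gamma}U_t$ is an embedding near the origin. We have shown that it identifies a neighbourhood of the origin in the analytic set $\{(\gamma,t):Z_t=0\}$ with a neighbourhood of $U$ in $\cS_q$. An analytic set is locally connected by piecewise $C^1$ arcs, and $dw=0$ on this one by Lemma \ref{var}. As $W$ is invariant under translations and changes of phase, it is locally constant on $\cS_q$. Also, the components of $\cS_q$ are open. Each of them is invariant under translations, and so meets the compact set $\{u\in\cS_q:u(0)=0\}$. Hence there are finitely many.
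\end{proof}

\end{document}
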